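\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ce}{\mathcal E^1}
\newcommand{\ct}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\nvol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}
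\DeclareMathOperator{\Capa}{Cap}

\begin{document}

\title{Direct Images and Stability Thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the curvature of fields of Bergman spaces of Stein domains to find the critical exponent in Moser--Trudinger inequalities for the complex Monge--Amp\`ere operator. For every big $(1,1)$-class on a compact K\"ahler klt pair it is the valuative $\delta$-invariant. Near an isolated log terminal singularity it is given by the normalized volume, as Guedj and Trusiani expected.
\end{abstract}
\maketitle

\section{Introduction}

Our subject is the best exponent in the Moser--Trudinger inequality on a compact K\"ahler space. Let $(X,\Delta)$ be an $n$-dimensional compact K\"ahler klt pair, let $\theta$ be a smooth closed $(1,1)$-form whose class $\xi$ is big, and let $\mu$ be a klt measure on $X$. (See Section \ref{setup} for definitions. On a first reading one may take $X$ smooth, $\theta$ K\"ahler and $\mu$ a volume form.) Let $E$ be the Monge--Amp\`ere energy and $\ce$ the space of $\theta$-psh functions of finite energy. The \emph{analytic threshold} $\delta^A(\xi,\mu)$ is the supremum of all $\lambda>0$ for which there is a constant $C$ with
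\begin{equation}\label{MT}
\log\int_X e^{-\lambda u}\,d\mu\le -\lambda E(u)+C\qquad\text{for all }u\in\ce .
\end{equation}
The \emph{valuative threshold} of \cite{FO18,BJ20,DZ24} is
\[
\delta(\xi,\mu)=\inf_F\frac{A_\mu(F)}{S(F)},\qquad
S(F)=\frac1{\vol(\xi)}\int_0^\infty\vol(\xi-xF)\,dx,
\]
where $F$ runs over the prime divisors over $X$ and $A_\mu$ is the log discrepancy. Our main result is that the two agree.

\begin{theorem}\label{main}
For every big class $\xi$ and every klt measure $\mu$ we have $\delta^A(\xi,\mu)=\delta(\xi,\mu)$.
\end{theorem}

This gives an existence theorem of Yau--Tian--Donaldson type in which the twisting form need not have a sign.

\begin{corollary}\label{KE}
If $0<\lambda<\delta(\xi,\mu)$, then $\langle(\theta+dd^cu)^n\rangle=e^{-\lambda u}\mu$ has a $\theta$-psh solution with minimal singularities. In particular, suppose that $X$ is smooth, $\xi$ is K\"ahler and $\mu$ is a volume form. Then for every smooth real $(1,1)$-form $\eta\in c_1(X)-\lambda\xi$ there is a K\"ahler form $\omega\in\xi$ with $\Ric\omega=\lambda\omega+\eta$.
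\end{corollary}

When $X$ is smooth and $\xi$ is the class of an ample $\R$-line bundle, Theorem \ref{main} is due to K. Zhang \cite{Zha24}, who had introduced $\delta^A$ in \cite{Zha21}. His proof quantizes the problem by means of the spaces $H^0(X,kL)$, and so it leaves transcendental classes open. Such classes were taken up by T. Darvas and K. Zhang \cite{DZ24}, who identified $\delta$ with a threshold defined along rays. To pass from rays to \eqref{MT} they use convexity of the Ding functional. This comes from a theorem of B. Berndtsson \cite{Ber15a} and requires $\Ric\mu\ge\lambda\theta$. The earlier work \cite{BBJ21} on projective manifolds also relies on convexity. On a Calabi--Yau manifold, for instance, the condition $\Ric\mu\ge\lambda\theta$ fails for every $\lambda>0$.

We replace the spaces $H^0(X,kL)$ with the Bergman spaces of small Stein open sets, which are always available. Along a geodesic these spaces form a Hilbert field of infinite rank. Following P. Upadrashta \cite{Upa23}, and before him Berndtsson \cite{Ber09} and X. Wang \cite{Wan17}, we write its curvature as the curvature of the ambient $L^2$ field minus the square of a second fundamental map, and we bound the latter by an $L^2$ estimate. The resulting positivity yields an inequality of Pr\'ekopa type with a multiplicative constant, but with no assumption of symmetry or of positive Ricci curvature.

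\begin{theorem}[= Theorem \ref{prekopa}]\label{prekopaintro}
Let $\mu$ be a klt measure on a space $X$, which need not be compact, and let $K\subset X$ be compact. There is a constant $C=C(X,K,\theta,\mu)$ such that every $\theta$-subgeodesic $(\vp_t)$ defined near $[0,1]$ with $\vp_0\le0$ satisfies
\[
\left(\int_Ke^{-\vp_1}d\mu\right)^{t}\le C\int_Xe^{-\vp_t}d\mu,\qquad 0<t<1.
\]
\end{theorem}

The constant does not grow with the length of the subgeodesic, and this is enough to take the place of convexity. Another consequence is that the semicontinuity theorem of J.-P. Demailly and J. Koll\'ar \cite{DK01} holds on klt spaces (Theorem \ref{DK}).

There is a local version of the problem. Let $(X,p)$ be an isolated log terminal singularity with adapted measure $\mu$, and let $\Omega$ be a small hyperconvex neighborhood of $p$. Denote by $\ct(\Omega)$ the bounded psh functions on $\Omega$ with zero boundary values and finite Monge--Amp\`ere mass. Let $\alpha(X,p)$ be the supremum of the $\alpha$ for which $\int_\Omega e^{-\alpha u}d\mu$ is bounded over all $u\in\ct(\Omega)$ of mass at most $1$. Let $\gamma(X,p)$ be the supremum of the $\gamma$ for which
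\[
\log\int_\Omega e^{-\gamma u}d\mu\le\frac{\gamma}{n+1}\int_\Omega(-u)(dd^cu)^n+C\qquad\text{for all }u\in\ct(\Omega).
\]
V. Guedj and A. Trusiani \cite{GT23} constructed K\"ahler--Einstein metrics of positive curvature near $p$ for exponents below $\gamma(X,p)$. They bounded $\gamma(X,p)$ from above in terms of C. Li's normalized volume $\nvol(p)$ and expected the bound to be an equality. We show that it always is.

\begin{theorem}[= Corollary \ref{isolated}]\label{localintro}
Every isolated log terminal singularity satisfies
\[
\alpha(X,p)=\nvol(p)^{1/n}\qquad\text{and}\qquad\gamma(X,p)=\frac{n+1}{n}\,\nvol(p)^{1/n}.
\]
\end{theorem}

At a smooth point these numbers are $n$ and $n+1$, as was shown in \cite{Dem09,ACKPZ,BB22}. See \cite{DWZ26} for recent work on domains in $\C^n$.

\subsection{Scope of results}
To our knowledge, without a positivity assumption on $\Ric\mu$, Theorem \ref{main} is new in each of the following cases.
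\begin{enumerate}
\item $X$ is smooth and $\xi$ is a K\"ahler class outside the real N\'eron--Severi space. This includes every K\"ahler class on a nonprojective manifold.
\item $\xi$ is big but not nef, even if it is the class of a line bundle.
\item $X$ has arbitrary klt singularities.
\end{enumerate}
Theorem \ref{localintro} is a special case of Theorem \ref{local}, which allows pairs and nonisolated singularities. We make no claim about the inequalities at the critical exponents themselves, nor about uniqueness in Corollary \ref{KE}. For uniqueness of twisted K\"ahler--Einstein currents see \cite{LSWZ26}.

Several of our arguments are adapted from earlier work. The use of dual norms on Bergman spaces comes from \cite{Ber06,Ber15b,BL16}. Once Theorem \ref{prekopaintro} is known, the proof of Theorem \ref{main} follows the plan of \cite{BBJ21,DZ24}, with the Legendre transform of \cite{RWN14}. Lemma \ref{residual} adapts the approximation argument of \cite{Dem09}; statements of this kind for isolated singularities appear in \cite{GT23}.

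\subsection{Organization of the paper}
Section \ref{setup} fixes notation and lists the facts that we quote. In Section \ref{fields} we compute the curvature of the field of Bergman spaces and prove Theorem \ref{prekopaintro}. Section \ref{integrability} draws the consequences for integrability of psh functions. The compact case is treated in Section \ref{compact} and the local case in Section \ref{germs}.

\section{The geometric setup}\label{setup}

\subsection{Notation}\label{notation}
We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\dbar$, and we normalize $\Ric$ so that it represents $c_1(X)$. Throughout, $X$ is a normal complex space of pure dimension $n$ and $\Delta$ is an effective $\mathbb Q$-divisor with $K_X+\Delta$ $\mathbb Q$-Cartier. Write $X^\circ=X_{\rm reg}\setminus\operatorname{supp}\Delta$.

A local generator $\sigma$ of $r(K_X+\Delta)$ defines a volume form $\mu_\sigma=|\sigma|^{2/r}$ on $X^\circ$, which we extend by zero. It is \emph{Ricci flat}: the logarithm of its density in any coordinates is pluriharmonic. We assume that $(X,\Delta)$ is klt, which means that $\mu_\sigma$ has locally finite mass on $X$. An \emph{adapted measure} $\mu_0$ is locally a smooth positive multiple of some $\mu_\sigma$. On a log resolution it has a density in $L^p_{\rm loc}$ for some $p>1$. A \emph{klt measure} is a locally finite measure $\mu=e^{-\psi}\mu_0$ with $\psi$ quasi-psh.

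Let $F$ be a prime divisor on a smooth modification of $X$, with equation $z_1=0$ near a general point. The log discrepancy $A(F)>0$ is defined by the condition that the density of $\mu_0$ is comparable to $|z_1|^{2A(F)-2}$ there. For a quasi-psh function $u$, let $\ord_F(u)$ be its generic Lelong number along $F$. This is the largest $x$ such that $u\le x\log|z_1|^2+O(1)$. We put
\[
A_\mu(F)=A(F)-\ord_F(\psi).
\]

The form $\theta$ is always locally $dd^c$ of a smooth function. A \emph{$\theta$-subgeodesic} on an open interval $I$ is a family $(\vp_t)_{t\in I}$ such that $(\tau,x)\mapsto\vp_{\operatorname{Re}\tau}(x)$ is $\theta$-psh on $\{\operatorname{Re}\tau\in I\}\times X^\circ$.

\subsection{Big classes}\label{big}
Suppose that $X$ is compact, connected and K\"ahler. All modifications are then taken to be K\"ahler. We fix a log resolution $Y\to X$ that is an isomorphism over $X^\circ$, and omit pullbacks from the notation. Since $X$ is normal, the $\theta$-psh functions on $X$ and on $Y$ are the same.

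Assume that $\vol(\xi)>0$, and let $V_\theta$ be the largest nonpositive $\theta$-psh function. A $\theta$-psh function $u$ has \emph{minimal singularities} if $u-V_\theta$ is bounded. Put $\MA(u)=\vol(\xi)^{-1}\langle(\theta+dd^cu)^n\rangle$, where the brackets denote the nonpluripolar product. The energy $E$ is the primitive of $\MA$ with $E(V_\theta)=0$, and $\ce=\{E>-\infty\}$. We quote the following facts.

\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The nonpluripolar product is local in the plurifine topology and invariant under modifications. The volume of a big class is the largest nonpluripolar mass of a positive current in it. Positive currents in classes that are not big have mass zero \cite{BEGZ}.

\item\label{P2} The functional $E$ is increasing, upper semicontinuous on $L^1(Y)$ and continuous along decreasing sequences, and $E(u+c)=E(u)+c$. If $u,w\in\ce$, then $\MA(u)$ is a probability measure and
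\[
\int(u-w)\MA(u)\le E(u)-E(w)\le\int(u-w)\MA(w).
\]
See \cite{BEGZ,DDL18b}.

\item\label{P3} Let $u_0,u_T$ have minimal singularities. The upper envelope of the subgeodesics on $(0,T)$ with boundary values at most $u_0,u_T$ is a subgeodesic $(\vp_t)$, called the \emph{geodesic}. It has these boundary values and is uniformly Lipschitz in $t$, and $E(\vp_t)$ is affine \cite[Section 3]{DDL18a}.

\item\label{P4} If $(\tau,x)\mapsto\vp_{\operatorname{Re}\tau}(x)$ is $\theta$-psh on $\{\operatorname{Re}\tau\in I\}\times Y$, then $\inf_{t\in I}\vp_t$ is $\theta$-psh or identically $-\infty$ \cite{Kis78}.
\end{enumerate}

For $x\ge0$ let $v_F(x)=\vol(\xi-xF)/\vol(\xi)$. This is a nonincreasing function with values in $[0,1]$, and $S(F)=\int_0^\infty v_F$. Subtracting $x[F]$ from a current does not change its nonpluripolar product, so \ref{P1} gives
\begin{equation}\label{mass}
\ord_F(u)\ge x\quad\Longrightarrow\quad\int\MA(u)\le v_F(x).
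\end{equation}
If $v_F(x)>0$, equality holds for some $u$ with $\ord_F(u)\ge x$. To find one, add $x[F]$ to a current of largest mass in $\xi-xF$.

\section{Fields of Bergman spaces}\label{fields}

\subsection{Curvature formula}
Let $M$ be a Stein manifold with a Ricci flat volume form $\mu_\sigma$. Let $\Phi$ be psh on $\{\operatorname{Re}\tau\in I\}\times M$ and independent of $\operatorname{Im}\tau$. Consider the field of Bergman spaces
\[
\mathcal H_t=\Big\{f\in\mathcal O(M):\ \norm f_t^2:=\int_M|f|^2e^{-\Phi_t}d\mu_\sigma<\infty\Big\},\qquad t\in I.
\]
A compactly supported probability measure $\nu$ on $M$ defines a section of the dual field, whose square norm is
\[
\kappa(t)=\sup\Big\{\Big|\int f\,d\nu\Big|^2:\ f\in\mathcal H_t,\ \norm f_t\le1\Big\}.
\]
The next proposition is a form of the positivity theorems in \cite{Ber06,Ber09,Wan17,Upa23}. We include the proof because we need singular weights on an arbitrary Stein manifold.

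\begin{proposition}\label{convex}
For $t_0,t_1\in I$ and $0<s<1$ we have
\[
\kappa\big((1-s)t_0+st_1\big)\le\kappa(t_0)^{1-s}\kappa(t_1)^s.
\]
\end{proposition}

\begin{proof}
First replace $M$ with a Stein open set $D\Subset M$ containing the support of $\nu$, and suppose that $\Phi$ is smooth and strictly psh up to the boundary. The norms $\norm\cdot_t$ are then equivalent and depend smoothly on $t$. Hence the element $k=k_t$ defined by $(f,k_t)_t=\int f\,d\nu$ is smooth in $t$, and $\kappa=\norm k^2=\int k\,d\nu$.

Let $P$ be the Bergman projection at time $t$, and let dots denote derivatives in $t$. Differentiating the definition of $k_t$ gives $\dot k=P(\dot\Phi k)$. Therefore $\dot\kappa=(\dot k,k)=(\dot\Phi k,k)$ and
\begin{align}
\ddot\kappa&=(\ddot\Phi k,k)+2\Vert\dot k\Vert^2-\Vert\dot\Phi k\Vert^2\nonumber\\
&=\Vert\dot k\Vert^2+\Big[(\ddot\Phi k,k)-\Vert P^\perp(\dot\Phi k)\Vert^2\Big].\label{gauss}
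\end{align}
The bracket is the Gauss formula for the curvature of $\mathcal H$, and $P^\perp(\dot\Phi k)$ is the second fundamental map up to a constant factor.

The function $P^\perp(\dot\Phi k)$ is the solution of smallest norm to $\dbar w=k\,\dbar\dot\Phi$. Regard functions as $(n,0)$-forms with values in $-K_D$. Since $\mu_\sigma$ is Ricci flat, H\"ormander's estimate gives
\[
\Vert P^\perp(\dot\Phi k)\Vert^2\le\int_D|\dbar\dot\Phi|^2_{\sqrt{-1}\partial\dbar\Phi_t}\,|k|^2e^{-\Phi_t}d\mu_\sigma\le(\ddot\Phi k,k).
\]
The second inequality holds pointwise because $\Phi$ is psh in $(\tau,x)$. So the bracket in \eqref{gauss} is nonnegative, and $\kappa\ddot\kappa\ge\norm k^2\Vert\dot k\Vert^2\ge\dot\kappa^2$. Thus $\log\kappa$ is convex.

In general, exhaust $M$ by Stein open sets $D_j\Subset M$. Embed $M$ in some $\C^N$, compose $\Phi$ with a holomorphic retraction of a neighborhood onto $M$, convolve with a radial kernel of radius $\ve_j\downarrow0$, and add $\ve_j(t^2+|z|^2)$. This produces weights $\Phi^j$ of the kind just considered, defined near $[t_0,t_1]\times\overline{D_j}$ and decreasing to $\Phi$.

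The corresponding numbers $\kappa_j(t)$ decrease, and $\kappa_j(t)\ge\kappa(t)$. The extremal functions for $\kappa_j(t)$ form a normal family. A limit $f$ satisfies $\int_{D_i}|f|^2e^{-\Phi^i_t}d\mu_\sigma\le1$ for every $i$, so $\norm f_t\le1$. It also satisfies $|\int f\,d\nu|^2=\lim\kappa_j(t)$. Hence $\kappa_j(t)\to\kappa(t)$, and the inequality passes to the limit.
\end{proof}

\subsection{Bergman spaces of a klt pair}
Let $\Omega\Subset X$ be a Stein open set, and let $\sigma$ be a generator near $\overline\Omega$. Choose a holomorphic function on $\Omega$ whose zero set $Z$ is nowhere dense and contains $\Omega\setminus X^\circ$. Then $M=\Omega\setminus Z$ is a Stein manifold, on which $\mu_\sigma$ is Ricci flat.

\begin{lemma}\label{extend}
Every $f\in\mathcal O(M)\cap L^2(\mu_\sigma)$ extends holomorphically to $\Omega$. For each compact $K\subset\Omega$ there is $C_0\ge1$ such that $\sup_K|f|^2\le C_0\int_M|f|^2d\mu_\sigma$ for all such $f$.
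\end{lemma}

\begin{proof}
Since $\Delta$ is effective, $\mu_\sigma$ dominates a smooth volume form locally on $\Omega_{\rm reg}$. So $f$ extends to $\Omega_{\rm reg}$, and then to $\Omega$ by normality. Convergence in $L^2(\mu_\sigma)$ implies pointwise convergence on the dense set $M$. The extension map into the Fr\'echet space $\mathcal O(\Omega)$ therefore has closed graph, and so it is continuous.
\end{proof}

\begin{theorem}\label{prekopa}
Let $\mu$ be a klt measure on $X$ and let $K\subset X$ be compact. There is $C=C(X,K,\theta,\mu)$ such that every $\theta$-subgeodesic on an open interval containing $[0,1]$ with $\vp_0\le0$ satisfies
\[
\left(\int_Ke^{-\vp_1}d\mu\right)^{t}\le C\int_Xe^{-\vp_t}d\mu,\qquad 0<t<1.
\]
\end{theorem}

\begin{proof}
Since $(\sum a_i)^t\le\sum a_i^t$, we may cover $K$ by finitely many small compact sets and treat each one separately. We may thus assume that $K\subset\Omega$ with $\Omega$ as above, that $\theta=dd^c\rho$ on $\Omega$ with $\rho\le0$ bounded, and that $\mu$ is comparable on $\Omega$ to $e^{-\psi}\mu_\sigma$ with $\psi\le0$ psh. Put $\Phi_t=\vp_t+\rho+\psi$. Then $\Phi$ is psh and $\Phi_0\le0$. The measures $e^{-\Phi_t}\mu_\sigma$ and $e^{-\vp_t}\mu$ are comparable, with constants independent of $\vp$ and $t$.

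Let $K'\subset K\cap M$ be a compact set of positive measure and let $b>0$. We apply Proposition \ref{convex} to
\[
\nu=\frac1a\,\mathbf 1_{K'}\min(e^{-\Phi_1},b)\,\mu_\sigma,\qquad a=\int_{K'}\min(e^{-\Phi_1},b)\,d\mu_\sigma .
\]
Lemma \ref{extend} and $\Phi_0\le0$ give $\kappa(0)\le C_0$. Since $|\int f\,d\nu|^2\le\int|f|^2d\nu\le a^{-1}\norm f_1^2$, we have $\kappa(1)\le a^{-1}$. If $\norm1_t=\infty$ there is nothing to prove. Otherwise the test function $f=1$ gives $\kappa(t)\ge\norm1_t^{-2}$. Hence
\[
a^t\le C_0^{1-t}\int_Me^{-\Phi_t}d\mu_\sigma .
\]
Now let $b\to\infty$ and let $K'$ exhaust $K\cap M$.
\end{proof}

The family of domains $\{u<-s\}$ is a limiting case. For it we obtain an analogue of Borell's lemma in convex geometry.

\begin{corollary}\label{borell}
Let $\mu$ be a klt measure of finite total mass and let $K\subset X$ be compact. There is a constant $C$ such that every psh function $u\le0$ on $X$ satisfies
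\[
\mu\big(K\cap\{u\le-s\}\big)^{s_0/s}\le C\mu\big(\{u\le-s_0\}\big),\qquad0<s_0<s.
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{prekopa} with $\theta=0$ to $\vp_t=k\max(u+ts,0)$ at $t=s_0/s$, and let $k\to\infty$.
\end{proof}

\section{Integrability on klt spaces}\label{integrability}

\subsection{Semicontinuity}
For a volume form on a manifold, the next theorem combines the main result of \cite{DK01} with the openness theorem. Related effective estimates can be found in \cite{Ber15b,GZ15b}.

\begin{theorem}\label{DK}
Let $\mu$ be a klt measure on $X$. Let $u_j$ and $u$ be $\theta$-psh functions, uniformly bounded above, with $u_j\to u$ in $L^1_{\rm loc}(X^\circ)$. Suppose that $e^{-u}$ is $\mu$-integrable near a compact set $K$. Then there is $p>1$ such that $\int_Ke^{-pu_j}d\mu$ is bounded for large $j$, and $e^{-u_j}\to e^{-u}$ in $L^1(K,\mu)$.
\end{theorem}

\begin{proof}
The statement is local. We may therefore assume that $\theta=0$, that $u_j\le0$, and that $\mu(X)$ and $\int_Xe^{-u}d\mu$ are finite. Then $u_j\to u$ in $\mu$-measure, and $e^s\mu(\{u\le1-s\})\to0$ as $s\to\infty$.

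With $C$ as in Corollary \ref{borell}, choose $s_0$ so that $C\mu(\{u\le1-s_0\})<e^{-s_0-1}$. For large $j$ we then have $C\mu(\{u_j\le-s_0\})\le e^{-s_0-1}$. It follows that
\[
\mu\big(K\cap\{u_j\le-s\}\big)\le e^{-(1+1/s_0)s}\qquad\text{for }s>s_0.
\]
This proves the bound for $1<p<1+1/s_0$. Convergence follows from uniform integrability.
\end{proof}

\begin{remark}
One cannot simply pull back to a resolution, because there $\mu$ may vanish along a divisor. Semicontinuity is false for general measures of that kind. An example is $|z_1|^2dV$ on $\C^2$ with $u_j=\log|z_1+z_2/j|^2$.
\end{remark}

\subsection{A valuative criterion}
We need one direction of the valuative criterion for integrability \cite{BFJ08,BBJ21,DZ24}.

\begin{lemma}\label{valuative}
Let $X$ be compact K\"ahler and let $\mu$ be a klt measure. There is $c>0$ such that $A_\mu(F)\ge cA(F)$ for all $F$. If $u$ is quasi-psh and $\int_Xe^{-u}d\mu=\infty$, then
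\[
\sup_F\frac{\ord_F(u)}{A_\mu(F)}\ge1.
\]
\end{lemma}

\begin{proof}
Theorem \ref{DK}, applied to $\mu_0$ and a constant sequence, gives $\int e^{-p\psi}d\mu_0<\infty$ for some $p>1$. Integrating near a general point of $F$, we find $p\ord_F(\psi)<A(F)$. So we may take $c=1-1/p$.

Put $w=u+\psi$ on $Y$. For $m\ge1$ let $g_i$ be local generators of the coherent multiplier ideal $\mathcal J(mw)$, and put $w_m=\frac1m\log\sum|g_i|^2$. By definition, $e^{m(w_m-w)}$ is locally integrable on $Y$. By Demailly's approximation theorem \cite{Dem92}, $w\le w_m+O(1)$.

Fix $\ve>0$. The density of $\mu_0$ is in $L^q$ for some $q>1$, so $e^{w_m-w}$ is locally in $L^{1+1/\ve}(\mu_0)$ when $m$ is large. Since $\int e^{-w}d\mu_0=\infty$, H\"older's inequality shows that $e^{-(1+\ve)w_m}$ fails to be $\mu_0$-integrable near some point. On a common log resolution of $\mathcal J(mw)$ and $(X,\Delta)$ the integrand is comparable to a monomial. Hence some divisor $F$ satisfies
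\[
A(F)\le(1+\ve)\ord_F(w_m)\le(1+\ve)\ord_F(w).
\]
Thus $\ord_F(u)\ge A_\mu(F)-\ve A(F)\ge(1-\ve/c)A_\mu(F)$.
\end{proof}

\section{The threshold of a big class}\label{compact}

In this section $X$ and $\xi$ are as in Section \ref{big}. We write $\delta=\delta(\xi,\mu)$ and
\[
L_\lambda(u)=\frac1\lambda\log\int_Xe^{-\lambda u}d\mu .
\]
Inequality \eqref{MT} says that $L_\lambda+E$ is bounded above on $\ce$.

\begin{lemma}\label{cont}
Let $0<\lambda<\delta$. Then $L_\lambda$ is finite on $\ce$ and continuous there for the topology of $L^1(Y)$.
\end{lemma}

\begin{proof}
If $u\in\ce$, then \eqref{mass} gives $v_F=1$ on $[0,\ord_F(u)]$. So $\ord_F(u)\le S(F)\le A_\mu(F)/\delta$ for every $F$. By Lemma \ref{valuative}, $L_\lambda(u)$ is finite. Continuity follows from Theorem \ref{DK}.
\end{proof}

\subsection{Construction of a ray}
This is the step in which Theorem \ref{prekopa} replaces convexity of the Ding functional.

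\begin{proposition}\label{ray}
Let $0<\lambda<\delta$ and suppose that \eqref{MT} fails. Then there are a constant $C$ and a subgeodesic $(\vp_t)_{t>0}$ on $Y$, nonpositive and nonincreasing in $t$, such that for almost every $t$
\begin{equation}\label{rayineq}
\sup\vp_t=0,\qquad E(\vp_t)\ge-t,\qquad L_\lambda(\vp_t)\ge t-C .
\end{equation}
\end{proposition}

\begin{proof}
There are $u_j\in\ce$ with $\sup u_j=0$ and $L_\lambda(u_j)+E(u_j)>j$. Replacing $u_j$ with $\max(u_j,V_\theta-k)$ for large $k$, we may assume that $u_j$ has minimal singularities. Put $T_j=L_\lambda(u_j)$. Since $E(u_j)\le0$, we have $T_j>j$. Also $E(u_j)\ge-T_j$.

Let $(\vp_{j,t})_{0\le t\le T_j}$ be the geodesic from $V_\theta$ to $u_j$. The constant path $u_j$ is a competitor in the envelope, so $u_j\le\vp_{j,t}\le0$ and $\sup\vp_{j,t}=0$. By \ref{P3},
\[
E(\vp_{j,t})=\frac t{T_j}E(u_j)\ge-t.
\]
Apply Theorem \ref{prekopa}, with $K=X$ and the form $\lambda\theta$, to $\lambda\vp_{j,t}$ on the interval $[\ve,T_j-\ve]$ rescaled to $[0,1]$. Letting $\ve\to0$ gives
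\[
L_\lambda(\vp_{j,t})\ge\frac t{T_j}L_\lambda(u_j)-C=t-C,
\]
where $C$ is independent of $j$ and $t$.

The functions $\vp_{j,t}$ are uniformly bounded in $L^1(Y)$. So a subsequence converges in $L^1_{\rm loc}(\{\operatorname{Re}\tau>0\}\times Y)$ to a subgeodesic $\vp_t\le0$. Along a further subsequence, $\vp_{j,t}\to\vp_t$ in $L^1(Y)$ for almost every $t$. For these $t$, \eqref{rayineq} follows from Hartogs' lemma, \ref{P2} and Lemma \ref{cont}. Finally, $t\mapsto\vp_t(x)$ is either identically $-\infty$ or convex and bounded above on $(0,\infty)$. It is therefore nonincreasing.
\end{proof}

\subsection{The Legendre transform}
Let $(\vp_t)$ be the ray of Proposition \ref{ray}, and put
\[
\chi_s=\inf_{t>0}(\vp_t+st),\qquad s\ge0.
\]
The function $\chi_0$ is the decreasing limit of $\vp_t$, so $\sup\chi_0=0$. Since $\chi_s\ge\chi_0$, every $\chi_s$ is $\theta$-psh by \ref{P4}. The map $s\mapsto\chi_s$ is concave and nondecreasing. Hence $s\mapsto\ord_F(\chi_s)$ is finite, convex and nonincreasing for each $F$. The next estimate is one half of the energy formula of \cite{RWN14,DZ24}.

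\begin{lemma}\label{energy}
For every prime divisor $F$ over $X$,
\[
\int_0^\infty\big(1-v_F(\ord_F\chi_s)\big)\,ds\le1 .
\]
\end{lemma}

\begin{proof}
Fix $t>0$ for which \eqref{rayineq} holds, and put
\[
w_s=\inf_{0<r<t}\big(\vp_r+s(r-t)\big).
\]
Then $w_0=\vp_t$ and $w_s\le-st$. For $s<s'$ we have $w_{s'}\le w_s\le w_{s'}+(s'-s)t$. Together with \ref{P4}, this shows that $w_s\in\ce$.

At a point where $w_{s'}<w_s$ we have $w_{s'}<\vp_t$. There the convex function $r\mapsto\vp_r+s'r$ is smaller at some $r<t$ than at $t$, so it increases on $[t,\infty)$. Thus $w_{s'}=\chi_{s'}-s't$ on the plurifine open set $\{w_{s'}<w_s\}$. By \ref{P1}, \ref{P2} and \eqref{mass},
\[
E(w_s)-E(w_{s'})\le\int_{\{w_{s'}<w_s\}}(w_s-w_{s'})\MA(\chi_{s'})\le(s'-s)\,t\,v_F(\ord_F\chi_{s'}).
\]
Sum this over a partition of $[0,R]$ and let the mesh tend to zero. The function $s\mapsto v_F(\ord_F\chi_s)$ is monotone and $E(w_R)\le-Rt$, so we obtain
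\[
-t\le E(\vp_t)\le-Rt+t\int_0^Rv_F(\ord_F\chi_s)\,ds .
\]
Divide by $t$ and let $R\to\infty$.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
We first show that $\delta^A\ge\delta$. Suppose that \eqref{MT} fails for some $0<\lambda<\delta$, and let $\vp_t$ and $\chi_s$ be as above.

We have $\vp_t+t\ge\chi_1$, and $\vp_t+t\ge\chi_0+t\to\infty$ almost everywhere. If $e^{-\lambda\chi_1}$ were $\mu$-integrable, dominated convergence would give $\int e^{-\lambda(\vp_t+t)}d\mu\to0$. This contradicts the last inequality in \eqref{rayineq}. So $\int e^{-\lambda\chi_1}d\mu=\infty$. As $\lambda<\delta$, Lemma \ref{valuative} provides a divisor $F$ with
\[
x_1:=\ord_F(\chi_1)>A_\mu(F)/\delta\ge S(F).
\]
By convexity there is $a\ge0$ such that $\ord_F(\chi_s)\ge x_1-a(s-1)$ for all $s\ge0$.

Since $x_1v_F(x_1)\le S(F)$, we have $v_F(x_1)<1$. If $a=0$, the integral in Lemma \ref{energy} is therefore infinite. If $a>0$, the substitution $x=x_1-a(s-1)$ shows that this integral is at least
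\[
\frac1a\int_0^{x_1+a}\big(1-v_F(x)\big)\,dx\ge\frac{x_1+a-S(F)}a>1 .
\]
Both cases contradict Lemma \ref{energy}. Hence $\delta^A\ge\delta$.

For the opposite inequality, suppose that \eqref{MT} holds for some $\lambda>0$ and fix $F$. Choose $h>0$ and an integer $k\ge1$ with $v_F(kh)>0$. Let $u_0=V_\theta$. For $1\le i\le k$, use the case of equality in \eqref{mass} to choose $u_i\le0$ with $\ord_F(u_i)\ge ih$ and $\int\MA(u_i)=v_F(ih)$. For $t>0$ the functions
\[
w_{i,t}=\max_{0\le l\le i}(u_l+lht)
\]
have minimal singularities, and $w_{i-1,t}\le(i-1)ht$. So on $\{u_i>-ht\}$ we have $w_{i,t}=u_i+iht$ and $w_{i,t}-w_{i-1,t}\ge u_i+ht$. By \ref{P1} and \ref{P2},
\[
E(w_{i,t})-E(w_{i-1,t})\ge\int\max(u_i+ht,0)\MA(u_i)=ht\,v_F(ih)+o(t)
\]
as $t\to\infty$. Thus $E(w_{k,t})\ge t\sum_{i=1}^khv_F(ih)+o(t)$.

Near a general point of $F$ we have $u_l\le lh\log|z_1|^2+O(1)$. Hence $w_{k,t}$ is bounded above, uniformly in $t$, on the part of a fixed coordinate polydisc where $|z_1|^2\le e^{-t}$. This set has $\mu$-measure at least $ce^{-A_\mu(F)t}$ for some $c>0$. Substituting $w_{k,t}$ in \eqref{MT} and letting $t\to\infty$ gives
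\[
\lambda\sum_{i=1}^khv_F(ih)\le A_\mu(F).
\]
Take $k$ maximal and let $h\to0$. We get $\lambda S(F)\le A_\mu(F)$, so $\lambda\le\delta$. \qed

\subsection*{Proof of Corollary \ref{KE}}
This is the variational method of \cite{BBGZ}. By Theorem \ref{DK} and H\"older's inequality, every klt measure has a density in $L^q(Y)$ for some $q>1$. Skoda's uniform integrability theorem therefore gives $\ve\in(0,\lambda)$ such that $L_\ve$ is bounded above on $\{\sup u=0\}$.

Choose $\lambda<\lambda'<\delta$. Interpolate between $\ve$ and $\lambda'$ by H\"older's inequality, and use Theorem \ref{main} at $\lambda'$. For $\sup u=0$ this gives
\[
L_\lambda(u)\le-bE(u)+C,\qquad b=\frac{\lambda'(\lambda-\ve)}{\lambda(\lambda'-\ve)}<1 .
\]
So $E$ is bounded along a normalized maximizing sequence for $L_\lambda+E$. By compactness, \ref{P2} and Lemma \ref{cont}, there is a maximizer $u\in\ce$.

For a continuous function $f$ on $Y$, let $u_t$ be the largest $\theta$-psh function below $u+tf$. The function $E(u_t)$ has derivative $\int f\MA(u)$ at $t=0$ \cite[Section 4]{BBGZ}. Moreover,
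\[
L_\lambda(u+tf)+E(u_t)\le L_\lambda(u_t)+E(u_t)\le L_\lambda(u)+E(u),
\]
with equality at $t=0$. Differentiating shows that $\MA(u)$ is a multiple of $e^{-\lambda u}\mu$. After adding a constant, $u$ solves the equation. Since $e^{-\lambda u}\mu$ is again a klt measure, $u$ has minimal singularities by \cite[Theorem B]{BEGZ}.

In the smooth K\"ahler case, $\delta$ does not depend on the volume form. Take $\theta$ K\"ahler and choose $\mu$ with $\Ric\mu=\lambda\theta+\eta$. The bounded solution $u$ is smooth by \cite{ST11}, and $\omega=\theta+dd^cu$ is the required form. \qed

\section{The threshold of a singularity}\label{germs}

In this section $(X,\Delta)$ is a klt pair, and $X$ is a closed analytic subset of a ball $B\subset\C^N$ of diameter at most $1$. We assume that there is a generator $\sigma$ on all of $X$, and put $\mu=\mu_\sigma$. Every klt germ has a representative of this form.

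Let $\Omega\Subset X$ be hyperconvex, meaning that it has a continuous negative psh exhaustion. Choose a ball $B'\Subset B$ with $\Omega\Subset\Omega':=X\cap B'$. For $y\in X$ put $g_y=\log|z-y|^2\le0$.

For an $\fm_x$-primary ideal $\fa=(f_1,\dots,f_l)\subset\mathcal O_{X,x}$ write $|\fa|^2=\sum|f_i|^2$. Let $\mult(\fa)$ be its multiplicity, and let $\lct(\fa)$ be the supremum of the $c$ for which $|\fa|^{-2c}$ is $\mu$-integrable near $x$. Put
\[
\nvol(x)=\inf_{\fa}\ \lct(\fa)^n\mult(\fa).
\]
For algebraic germs this is Li's normalized volume \cite{Li18}, by a theorem of Y. Liu \cite{Liu18}.

For $u\in\ct(\Omega)$ let $E_\Omega(u)=\frac1{n+1}\int_\Omega u\,(dd^cu)^n$. We quote the following facts from pluripotential theory on complex spaces \cite{BT82,Bed82,Dem85,Dem09}. They apply to any hyperconvex open set.

\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} If $u\in\ct(\Omega)$ and $w$ is psh with $u\le w\le0$, then $w\in\ct(\Omega)$. Moreover $\int(dd^cw)^n\le\int(dd^cu)^n$ and $|E_\Omega(w)|\le|E_\Omega(u)|$.

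\item\label{L2} For compact $K\subset\Omega$, let $h_{K,\Omega}$ be the regularized upper envelope of the nonpositive psh functions that are at most $-1$ on $K$. It belongs to $\ct(\Omega)$ and equals $-1$ on $K$ outside a pluripolar set. Its Monge--Amp\`ere measure is carried by $K$ and has mass $\Capa(K,\Omega)$. The capacity decreases when $\Omega$ grows, and it is positive if $\mu(K)>0$.

\item\label{L3} For psh functions that are locally bounded outside a point $x$, the operator $(dd^c\,\cdot\,)^n$ is defined and is weakly continuous along monotone sequences with limit in this class. If $w\le w'+O(1)$ near $x$, then $(dd^cw')^n(\{x\})\le(dd^cw)^n(\{x\})$. Finally, $(dd^c\log|\fa|^2)^n(\{x\})=\mult(\fa)$.
\end{enumerate}

We also use the Ohsawa--Takegoshi theorem for a point in a Stein manifold \cite{Ohs01,GZ15a}, with the polar function $ng_y$. Let $M=\Omega'\setminus Z$ be as in Lemma \ref{extend}, and let $J\mu$ be the Euclidean volume form of $M\subset\C^N$. For every psh function $w$ on $M$ and every $y\in M$ with $w(y)>-\infty$, there is $f\in\mathcal O(M)$ such that
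\begin{equation}\label{OT}
f(y)=1,\qquad\int_M|f|^2e^{-w}d\mu\le C_n\,\frac{e^{-w(y)}}{J(y)} .
\end{equation}
Up to a constant, $J=\sum_{|I|=n}|(dz_I)^{\otimes r}/\sigma|^{2/r}$. The quotients in this sum are holomorphic on $X_{\rm reg}$, and hence on $X$. So $\log J$ is psh on $X$. Rescaling $\sigma$, we may assume that $J\le1$ on $\Omega'$.

\subsection{Residual mass}

\begin{lemma}\label{residual}
Let $x\in\Omega'$ and let $b$ be a positive integer. Let $u$ be psh on $\Omega'$ with $bg_x\le u\le0$. If $\beta>0$ and $e^{-\beta u}$ is not $\mu$-integrable near $x$, then
\[
\nvol(x)\le\beta^n\,(dd^cu)^n(\{x\}).
\]
\end{lemma}

\begin{proof}
For an integer $m>\beta$ let $H_m=\mathcal O(\Omega')\cap L^2(e^{-mu}\mu)$. Let $\fa_m\subset\mathcal O_{X,x}$ be the ideal generated by $H_m$, with generators chosen in $H_m$. The hypotheses give $\fm_x^{mb}\subset\fa_m\subset\fm_x$.

If $0<c<\lct(\fa_m)$, H\"older's inequality shows that
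\[
e^{-\frac{mc}{1+c}u}=\big(|\fa_m|^2e^{-mu}\big)^{\frac c{1+c}}\big(|\fa_m|^{-2c}\big)^{\frac1{1+c}}
\]
is integrable near $x$. Hence $mc/(1+c)<\beta$, and so
\begin{equation}\label{lctbound}
\lct(\fa_m)\le\frac\beta{m-\beta}.
\end{equation}

The elements of $H_m$ with germ in $\fm_x^{mb}$ form a closed subspace of finite codimension. By the uniform boundedness principle they satisfy $|f(z)|\le C_m\norm f\,|z-x|^{mb}$ on a fixed neighborhood of $x$. It follows that $|f|\le C_m\norm f\,|\fa_m|$ near $x$ for all $f\in H_m$.

Apply this to the functions given by \eqref{OT} with $w=mu$. They lie in $H_m$ by Lemma \ref{extend}, and we obtain $e^{mu}J\le C_m|\fa_m|^2$ near $x$. Since also $\fm_x^{mb}\subset\fa_m$, we get
\[
w_m:=\max\Big(u+\frac1m\log J,\ bg_x\Big)\le\frac1m\log|\fa_m|^2+O(1)
\]
near $x$. The functions $w_m$ increase to $u$ almost everywhere. By \ref{L3},
\[
\limsup_{m\to\infty}\frac{\mult(\fa_m)}{m^n}\le\limsup_{m\to\infty}\,(dd^cw_m)^n(\{x\})\le(dd^cu)^n(\{x\}).
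\]
Together with \eqref{lctbound}, this proves the lemma.
\end{proof}

\subsection{The critical exponents}

\begin{theorem}\label{local}
Let $\alpha>0$ and $\gamma=\frac{n+1}n\alpha$. If $\alpha^n<\inf_{x\in\overline\Omega}\nvol(x)$, there is a constant $C$ such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item $\mu(K)\le C\exp\big(-\alpha\Capa(K,\Omega)^{-1/n}\big)$ for all compact $K\subset\Omega$.
\item $\int_\Omega e^{-\alpha u}d\mu\le C$ for all $u\in\ct(\Omega)$ with $\int_\Omega(dd^cu)^n\le1$.
\item $\log\int_\Omega e^{-\gamma u}d\mu\le-\gamma E_\Omega(u)+C$ for all $u\in\ct(\Omega)$.
\end{enumerate}
Conversely, each of (a), (b) and (c) implies that $\alpha^n\le\nvol(x)$ for all $x\in\Omega$.
\end{theorem}

\begin{proof}
Choose an integer $b$ so large that $\beta=\alpha+N/b$ satisfies $\beta^n<\inf_{\overline\Omega}\nvol$. Suppose that (a) fails. Then there are compact sets $K_j\subset\Omega$ with
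\[
\mu(K_j)>je^{-\alpha s_j},\qquad s_j=\Capa(K_j,\Omega)^{-1/n}.
\]
Since $\mu(\Omega)$ is finite, $s_j\to\infty$. The set $K_j$ can be covered by $O(e^{Ns_j/b})$ balls $\{bg_y\le-s_j\}$ with centers $y\in K_j$. For large $j$ one of these balls, with center $y_j$, meets $K_j$ in a set $K_j'$ with $\mu(K_j')\ge e^{-\beta s_j}$.

Put $u_j=s_jh_{K_j',\Omega'}$. By \ref{L2} it has mass at most $1$, and $u_j=-s_j$ almost everywhere on $K_j'$. Also $u_j\ge bg_{y_j}$, because $bg_{y_j}/s_j$ is a competitor in the envelope. Passing to a subsequence, we have $y_j\to x\in\overline\Omega$ and $u_j\to u$ in $L^1_{\rm loc}$, where $u$ is psh on $\Omega'$ and $bg_x\le u\le0$. The functions $(\sup_{i\ge j}u_i)^*$ decrease to $u$, and they have mass at most $1$ by \ref{L1}. So $u$ has mass at most $1$ by \ref{L3}.

Now apply Corollary \ref{borell} on $\Omega'$, with the compact set $\overline\Omega$. For $0<s<s_j$ it gives
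\[
C\mu(\{u_j\le-s\})\ge\mu(K_j')^{s/s_j}\ge e^{-\beta s}.
\]
Since $u_j\to u$ in measure, $C\mu(\{u\le1-s\})\ge e^{-\beta s}$ for all $s>0$. Thus $e^{-\beta u}$ is not integrable on $\Omega'$. As $u\ge bg_x$, it is not integrable near $x$. Lemma \ref{residual} gives $\nvol(x)\le\beta^n$, a contradiction. This proves (a).

For (b) and (c), apply (a) with an admissible $\alpha'>\alpha$, and put $\gamma'=\frac{n+1}n\alpha'$. Let $u\in\ct(\Omega)$, let $K\subset\{u\le-s\}$ be a compact set of positive measure, and put $c=\Capa(K,\Omega)$. Since $u\le sh_{K,\Omega}$, \ref{L1} and \ref{L2} give
\[
s^nc\le\int_\Omega(dd^cu)^n,\qquad s^{n+1}c\le(n+1)|E_\Omega(u)| .
\]
If $u$ has mass at most $1$, the first inequality yields $\mu(\{u\le-s\})\le Ce^{-\alpha's}$. This proves (b).

By the inequality of arithmetic and geometric means,
\[
s\le\frac n{n+1}c^{-1/n}+\frac{s^{n+1}c}{n+1}\le\frac n{n+1}c^{-1/n}+|E_\Omega(u)| .
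\]
Hence $\mu(\{u\le-s\})\le C\min\big(1,e^{-\gamma'(s-|E_\Omega(u)|)}\big)$. Integrating against $\gamma e^{\gamma s}ds$ proves (c).

For the converse, note that (b) and (c) each imply (a) with the same $\alpha$. To see this, take $u=\Capa(K,\Omega)^{-1/n}h_{K,\Omega}$. So assume (a), and let $\fa$ be an $\fm_x$-primary ideal with $x\in\Omega$. Choose a reduction $f=(f_1,\dots,f_n)$ of $\fa$. Then $G=\log|f|^2$ satisfies $G=\log|\fa|^2+O(1)$ and $(dd^cG)^n=\mult(\fa)\delta_x$ near $x$.

After multiplying $f$ by a large constant, the inequality $G<0$ cuts out a small hyperconvex neighborhood $\Omega_0\Subset\Omega$ of $x$. Put $K_s=\Omega_0\cap\{G\le-s\}$. The function $\max(G/s,-1)$ lies below $h_{K_s,\Omega_0}$, and by Stokes' theorem its mass is $\mult(\fa)/s^n$. Therefore $\Capa(K_s,\Omega)\le\mult(\fa)/s^n$, and (a) gives
\[
\mu(K_s)\le C\exp\big(-\alpha\mult(\fa)^{-1/n}s\big).
\]
It follows that $\lct(\fa)\ge\alpha\mult(\fa)^{-1/n}$. Taking the infimum over $\fa$ completes the proof.
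\end{proof}

\begin{corollary}\label{isolated}
Suppose that $\Delta=0$ and that $p\in\Omega$ is the only singular point of $X$. Then $\alpha(X,p)=\nvol(p)^{1/n}$ and $\gamma(X,p)=\frac{n+1}n\nvol(p)^{1/n}$.
\end{corollary}

\begin{proof}
At a smooth point, $\nvol=n^n$ by \cite{dFEM}. An isolated singularity is algebraic \cite{Art69}, so $\nvol(p)\le n^n$ by \cite{LX19}. The infimum of $\nvol$ over $\overline\Omega$ is therefore attained at $p$, and Theorem \ref{local} applies.
\end{proof}

\end{document}
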